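\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title{Immortal Ricci Flows on Rational Surfaces and a Converse to the Hitchin--Thorpe Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every K\"ahler Ricci flow on a rational surface becomes singular in finite time. We show that the smooth topology does not force this: $\CP$, the Hirzebruch surfaces and the cubic surface all carry immortal Ricci flows. More generally, so does every standard simply connected four-manifold satisfying the strict Hitchin--Thorpe inequality, except possibly when $2\chi-3|\sigma|\in\{1,2,5\}$. In the spin case there are no exceptions.
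\end{abstract}
\tableofcontents

\section{Introduction}

A solution of the Ricci flow
\[
\partial_tg=-2\Ric(g)
\]
on a closed manifold is \emph{immortal} if it exists for all future time. For K\"ahler flows on a compact surface, immortality is decided by the canonical class, and on a rational or ruled surface every solution develops a finite time singularity.

These singularities are now well understood. Xu--Zhang proved that the collapse of a ruled surface is of Type I and is modeled on $\mathbb P^1\times\mathbb C$ \cite{XZ1}; see also Jian--Song \cite{JS}. Singular fibers were then treated in \cite{CCHZ,XZ2}. Together with the noncollapsing case \cite{CHM} and the classical Fano case, this settles the Type I conjecture for surfaces.

It is natural to ask how much of this picture belongs to the underlying smooth manifold. In dimension three, topology alone forces singularities: a closed simply connected three-manifold has no immortal flow \cite{Per,CM}.

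\begin{question}
Does every Ricci flow on a rational surface become singular in finite time? Which simply connected four-manifolds carry an immortal flow?
\end{question}

The expected obstruction is the Hitchin--Thorpe inequality $2\chi\ge3|\sigma|$, where $\chi$ is the Euler characteristic and $\sigma$ is the signature. Fang--Zhang--Zhang studied it for nonsingular solutions \cite{FZZ}. By the formula
\begin{equation}\label{HT}
2\chi\pm3\sigma=\frac1{4\pi^2}\int_M\Big(2|W^\pm|^2+\frac{R^2}{24}-\frac12|\mathring{\Ric}|^2\Big)dV,
\end{equation}
it holds whenever there is a flow with $\int_M|\Ric|^2dV\to0$.

We prove that there is almost no other obstruction. Call $M$ \emph{standard} if, up to orientation, it is diffeomorphic to $p\CP\#q\CPb$ or to $mK3\#\ell(S^2\times S^2)$, with $p,q,m,\ell\ge0$.

\begin{theorem}[Main Theorem]\label{main}
Let $M$ be a standard simply connected four-manifold with
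\[
2\chi-3|\sigma|>0,\qquad 2\chi-3|\sigma|\notin\{1,2,5\}.
\]
Then $M$ carries an immortal Ricci flow with uniformly bounded curvature and $\int_M|\Ric|^2dV\to0$. As $t\to\infty$, $(M,t^{-1}g(t))$ converges in the Gromov--Hausdorff sense to a closed three-orbifold of constant negative curvature.
\end{theorem}

For a spin manifold $2\chi-3|\sigma|$ is divisible by $4$. For a del Pezzo surface of degree at most $8$ it equals the degree, and for $\CP$ it equals $3$. This gives the following.

\begin{corollary}\label{cor}
The following manifolds carry immortal Ricci flows:
\begin{enumerate}
\item $\CP$, every Hirzebruch surface, and the del Pezzo surfaces of degrees $3,4,6,7$;
\item $mK3\#\ell(S^2\times S^2)$ for all $\ell\ge m\ge0$, which is exactly the range of the strict Hitchin--Thorpe inequality.
\end{enumerate}
\end{corollary}

The flows come from a gluing theorem that assumes neither symmetry nor stability. Nondegenerate instantons are defined in Section \ref{inst}.

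\begin{theorem}\label{glue}
Let $(O,g_O)$ be a closed hyperbolic three-orbifold and $S\subset O$ a nonempty finite set. Consider a circle orbibundle over $O\setminus S$, with structure group $\mathrm O(2)$, whose total space is a manifold. Suppose that over a punctured ball about each $p\in S$ it is isomorphic to the end of a nondegenerate instanton $K_p$. Let $M$ be the closed manifold obtained by inserting the $K_p$. Then $M$ carries an immortal Ricci flow with uniformly bounded curvature such that $\int_M|\Ric|^2dV\to0$ and $(M,t^{-1}g(t))\to(O,4g_O)$.
\end{theorem}

The closest earlier work is that of Deruelle--Ozuch \cite{DO}. Following Brendle--Kapouleas \cite{BK}, they constructed noncollapsed immortal flows by gluing stable ALE spaces to Einstein four-orbifolds; see also Lott \cite{Lott}. Our flows collapse, and their bubbles are ALF spaces. Surgery with a Euclidean black hole goes back to Anderson \cite{And}, and the hyperk\"ahler configurations that we use are those of Foscolo \cite{Fos}. For recent related constructions of Einstein and nearly Einstein metrics, see \cite{Kerr,Diam}. The topological step is a variant of Zeeman's twist spinning and Pao's circle actions \cite{Zee,Pao}. The nondegeneracy of our bubbles that are not hyperk\"ahler rests on a theorem of Andersson--Araneda \cite{AA}.

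We do not treat the values $2\chi-3|\sigma|=0,1,2,5$, and we do not prove that the Hitchin--Thorpe inequality holds for arbitrary immortal flows. Some of our bubbles are linearly unstable \cite{BO}, so these flows are not expected to be generic.

\paragraph{Outline of the proof of Main Theorem}
We first write $M$ as a singular circle fibration. Atiyah--Hitchin and Taub--NUT spaces supply signature and contribute nothing to $2\chi+3\sigma$. The base is made hyperbolic by introducing a cone angle along a single knot. Inserting a Kerr or Chen--Teo instanton on the knot removes its knotting from the topology of $M$, at a cost of $4$ or $3$ in $2\chi+3\sigma$.

We then perturb the model flow $4tg_O+d\tau^2$, with the instantons inserted, to an exact solution. The linearized equation is solved separately on the base and on the instantons, in the spirit of inner--outer gluing \cite{CDM}. Both problems are posed for all times, so that unstable modes are integrated from the future. The zero modes are absorbed by moving the instantons, which travel only a finite distance in $O$.

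\section{Preliminaries}

\subsection{ALF instantons}\label{inst}

Let $\mathcal P_N$ be the principal $\RR/2\pi\ZZ$-bundle of degree $N$ over $\RR^3\setminus\{0\}$. Let $\partial_\tau$ be its generator and $\theta$ its rotation and dilation invariant connection. Put $r=|y|$ and $g_0=dy^2+\theta^2$. Components of tensors refer to the coframe $(dy,\theta)$. In this section, $u=O(r^a)$ means $|\nabla^ju|\le C_jr^{a-j}$ for all $j$.

An \emph{instanton} is a complete nonflat Ricci-flat four-manifold $(K,g_K)$ with one end, identified with $\{r>R\}/\Gamma$, on which $g_K-g_0=O(r^{-1})$. Here $\Gamma$ is a finite group of fiber preserving isometries of $(\mathcal P_N,g_0)$, acting freely on $\mathcal P_N$ and effectively on $\RR^3$. Extend $r$ to a smooth function $r\ge1$ on $K$. Fix a large $R_0$ and a cutoff $\chi_0(r)$ equal to $0$ for $r\le R_0$ and to $1$ for $r\ge2R_0$.

We use two elementary facts. First, for $0<\alpha<1$ we have $\Delta r^{-\alpha}\le-cr^{-2-\alpha}$ near infinity. So $K$ has a positive Green function, and the potential of $r^{-2-\alpha}$ is at most $Cr^{-\alpha}$. By Kato's inequality, for a tensor $f$ on $K\times\RR$, the integral $u=\int_0^\infty e^{s\Delta}f(t-s)\,ds$ satisfies
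\begin{equation}\label{rough}
(\partial_t-\Delta)u=f,\qquad\sup r^\alpha|u|\le C\sup r^{2+\alpha}|f|.
\end{equation}
It is the only solution with $r^\alpha|u|$ bounded.

Second, suppose $u=O(r^a)$. Since the fibers have bounded length, the components of $u$ differ from their fiber averages $\bar u$ by $O(r^{-j})$ for every $j$, and $\Delta u=\Delta_{\RR^3}\bar u+O(r^{a-3})$. Hence the usual expansions in homogeneous harmonic functions on $\RR^3$ apply.

Let $\Delta_L=\Delta+2\mathring R$ be the Lichnerowicz Laplacian, and set
\[
\cK=\{h:\Delta_Lh=0,\ h=O(r^{-\epsilon})\text{ for some }\epsilon>0\},\qquad\cT=(\RR^3)^\Gamma .
\]
Elements of $\cK$ are $O(r^{-1})$. By interior estimates, $\cK$ contains the $L^2$ kernel.

Regard $v\in\cT$ as a horizontal vector field. Since $\Delta(\chi_0v)=O(r^{-3})$, there is a harmonic vector field
\[
Z_v=\chi_0v+\xi_v,\qquad\xi_v=O(r^{-5/6}).
\]
Then $o_v:=\Lie_{Z_v}g_K$ lies in $\cK$ and is $O(r^{-11/6})$. Therefore
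\begin{equation}\label{dipole}
o_v=\sum\nolimits_jA_j(v)\,\partial_j(r^{-1})+O(r^{-17/6})
\end{equation}
for constant tensors $A_j(v)$. The map $v\mapsto o_v$ is injective. Indeed, a Killing field preserves the distance to the compact set where $|\Rm|$ is maximal, whereas $Z_v$ has unbounded orbits if $v\ne0$.

\begin{definition}
The instanton $K$ is nondegenerate if $\cK=\{o_v:v\in\cT\}$.
\end{definition}

If $|h|+r|\nabla h|+r^2|\nabla^2h|$ is bounded, integration by parts and \eqref{dipole} give
\begin{equation}\label{pair}
\int_K\langle\Delta_Lh,o_v\rangle\,dV=0 .
\end{equation}

\subsection{Four families of instantons}

The \emph{Taub--NUT} space is $\RR^4$, with $\Gamma=1$ and $N=1$. The \emph{Atiyah--Hitchin} space is $S^4\setminus\mathbb{RP}^2$, with $N=-4$ and with $\Gamma=\ZZ_2$ acting by $y\mapsto-y$ and reversing the fibers. Its fundamental group $\ZZ_2$ is generated by the fiber. Both spaces are rotationally symmetric. With these signs of $N$ they are hyperk\"ahler for the same orientation, for which $W^+=0$; see \cite{Fos}.

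The \emph{Kerr} and \emph{Chen--Teo} metrics \cite{CT} have Killing fields $\partial_\tau,\partial_\phi$, where $\phi$ is the angle about an axis in $\RR^3$. Up to $O(r^{-1})$, their ends are the flat quotients
\[
(\RR^3\times\RR)\big/\big((\phi,\tau)\sim(\phi+2\pi\omega,\tau+\beta)\big).
\]
Each family is parametrized by $(\beta,\omega)$, with $\beta>0$, and with $\omega\in(-1,1)$ for Kerr and $\omega\in(0,1)$ for Chen--Teo; see \cite{BG}.

Kerr lives on $\RR^2\times S^2$, with angle $2\pi\tau/\beta$ on $\RR^2$ and longitude $\phi-2\pi\omega\tau/\beta$ on $S^2$. Inserting it is a surgery on a circle, and replacing $\omega$ by $\omega-1$ changes the framing by one full twist. Chen--Teo lives on $\CP\setminus S^1=(\RR^2\times S^2)\#\CP$. By reflecting the axis, it can be inserted with either orientation.

We always take $n\ge3$, $\beta=2\pi/n$ and $\omega\equiv1/n \pmod 1$. Then $N=0$, $\Gamma=\ZZ_n$, and $\cT$ is the axis. Both families are Hermitian \cite{AkA}, so the following rigidity theorem applies to them.

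\begin{theorem}[Andersson--Araneda \cite{AA}]\label{AA}
On a Kerr or Chen--Teo instanton, every solution $h=O(r^{-1})$ of the linearized Ricci-flat equation is the sum of a variation within the family and a Lie derivative of the metric.
\end{theorem}

\begin{proposition}\label{nondeg}
The instantons above are nondegenerate.
\end{proposition}

\begin{proof}
Let $h\in\cK$. Its trace and divergence are harmonic and decay, so they vanish.

In the hyperk\"ahler case write $h=\sum_{a=1}^3\omega_a\otimes\varphi_a$, where the $\omega_a$ are the parallel self-dual forms and the $\varphi_a$ are anti-self-dual. Each $\varphi_a=O(r^{-1})$ is annihilated by the Hodge Laplacian, hence is closed by integration by parts. Its leading term $B/r$, with $B$ constant and anti-self-dual, satisfies $dr\wedge B=0$. So $B=0$ and $\varphi_a\in L^2$.

By \cite{HHM}, the space of $L^2$ harmonic two-forms is the second cohomology of the compactification obtained by collapsing the fibers at infinity. This compactification is $\CP$ (up to orientation) for Taub--NUT and $S^4$ for Atiyah--Hitchin. Thus $\dim\cK$ is $3$ or $0$ respectively, which equals $\dim\cT$.

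In the other two cases, Theorem \ref{AA} gives $h=\dot g+\Lie_Vg_K$, where $\dot g$ corresponds to a variation $(\dot\beta,\dot\omega)$. On the universal cover of the end we have $\dot g=\Lie_Ug_K+O(r^{-1})$, where the deck transformation changes $U$ by $\pm(\dot\beta\partial_\tau+2\pi\dot\omega\partial_\phi)$. Put $X=U+V$, so that $\Lie_Xg_K=O(r^{-1})$. Integrating the identity
\[
\nabla^2X=\Rm*X+\nabla(\Lie_Xg_K)*g_K
\]
along rays gives $X=O(r)$ and $\nabla^2X=O(r^{-2})$ for bounded $\tau$.

The $n$-th power of the deck transformation is $\tau\mapsto\tau+2\pi$. It therefore changes $X$ by a bounded field, so $\dot\omega=0$. Next,
\[
\partial_\tau\langle X,\partial_\tau\rangle=\tfrac12(\Lie_Xg_K)(\partial_\tau,\partial_\tau)+\langle X,\nabla_{\partial_\tau}\partial_\tau\rangle=O(r^{-1}),
\]
so $\dot\beta=0$.

Hence $h=\Lie_Xg_K$ for a global vector field $X$, and $\nabla X$ converges at rate $r^{-1}$ to a constant skew matrix. This matrix annihilates $\partial_\tau$, by periodicity, and commutes with the rotation by $2\pi/n$. After subtracting a multiple of $\partial_\phi$, we therefore have $|X|\le C(1+\log r)$. Since $h$ is trace free and divergence free, $X$ is harmonic. It thus converges to a $\Gamma$-invariant constant $v+b\partial_\tau$. The maximum principle gives $X=Z_v+b\partial_\tau$, and so $h=o_v$.
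\end{proof}

\subsection{Circle fibrations over hyperbolic orbifolds}

Let $W$ be a compact connected oriented three-manifold, and let $\jmath$ act on each component of $\partial W$ as a nontrivial orientation preserving involution. Folding the boundary by $\jmath$ gives a closed orbifold $Q$ with isolated singularities $\RR^3/\pm1$. Its orientation cover consists of two copies of $W$ glued by $\jmath$. We use two blocks of this kind.

\emph{Block A.} Here $Q=T^3/\pm1$ and $W=T^2\times[0,1]$. Foscolo \cite{Fos} shows that $K3$ is obtained from a circle bundle over $Q$ minus $24$ points by inserting Atiyah--Hitchin spaces at the $8$ singular points and Taub--NUT spaces at $16$ regular points.

\emph{Block B.} Here $Q=S^3/\operatorname{diag}(1,-1,-1,-1)$ and $W$ is a hemisphere. Mark the two singular points, and four regular points on the image of a great circle through them. Circle bundles over the complement, twisted by the orientation character, exist for any local degrees with sum zero. An Atiyah--Hitchin end has degree $-2$ over $\mathbb{RP}^2$. So we may insert two Atiyah--Hitchin and four Taub--NUT spaces. Call the result $M_B$.

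\begin{lemma}
$M_B$ is diffeomorphic to $4\CPb$.
\end{lemma}

\begin{proof}
The group $\pi_1(M_B)$ is generated by the image of one Atiyah--Hitchin end, hence by the fiber, which is contractible in Taub--NUT. Each instanton has Euler characteristic one, so $\chi=6$.

Glue the instantons to a round base of radius comparable to $\sqrt t$, as in \eqref{approx} below. The resulting metrics have $|W^+|+|\Ric|\le C/t$ and volume at most $Ct^{3/2}$. So \eqref{HT} gives $\sigma=-4$.

Let $X$ generate the rotations about the great circle, and choose the connection $\theta$ with $X$-invariant curvature. Then $X$ lifts to $X^{\rm hor}+\mu\partial_\tau$, where $d\mu=-\iota_Xd\theta$ and $\mu$ is odd under the involution. This field is periodic and extends over each instanton as a Killing field. By Fintushel's theorem \cite{Fin} and the Poincar\'e conjecture, a closed simply connected four-manifold with a nontrivial smooth circle action is a connected sum of copies of $\CP$, $\CPb$ and $S^2\times S^2$. The lemma follows.
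\end{proof}

Now let $Q$ be the connected sum of $m\ge1$ copies of one block, formed in the interiors of the $W$'s. Let $M_0$ be the corresponding oriented fiber sum. The fibers are null-homotopic, so each sum adds an $S^2$-bundle over $S^2$. For Block A the sum respects the spin structures, and for Block B the two bundles give the same manifold. Thus
\begin{equation}\label{M0}
M_0=mK3\#(m-1)(S^2\times S^2)\quad\text{or}\quad M_0=4m\CPb\#(m-1)(S^2\times S^2).
\end{equation}
For $m=0$ put $Q=S^3$ and $M_0=S^3\times S^1$.

\begin{lemma}\label{knot}
There is a knot $L\subset Q$, avoiding the marked points and having an orientable neighborhood, such that the orbifold $O_n$ obtained by assigning order $n$ to $L$ is hyperbolic for all large $n$.
\end{lemma}

\begin{proof}
For $m=0$ take the figure-eight knot. Otherwise choose two free $\jmath$-orbits on each component of $\partial W$, and join these points by arcs in $W$ whose image in $Q$ is a single circle. This circle crosses the folded boundary an even number of times, so it preserves orientation.

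By Myers \cite[Theorem 1.1]{Mye}, after a homotopy fixing the endpoints, the exterior of the arcs is excellent: it is Haken, boundary irreducible, atoroidal and anannular. By \cite[Lemma 2.1]{Mye}, gluing excellent manifolds along essential boundary subsurfaces of negative Euler characteristic gives an excellent manifold. So the preimage of $L$ in the orientation cover has excellent exterior.

Thurston's hyperbolization and Dehn filling theorems now show that the orientation cover of $O_n$ is hyperbolic for large $n$. Hence $O_n$ is the quotient of a closed hyperbolic manifold by a finite smooth group action. Such an action is conjugate to an isometric one \cite{DL}.
\end{proof}

Over a tubular neighborhood $U=D^2\times L$, replace the trivial bundle by
\[
\big((D^2\times S^1)/\ZZ_n\big)\times L,
\]
where the generator rotates both factors by $2\pi/n$. The total space is smooth, and Kerr or Chen--Teo instantons can be inserted at any points of $L$.

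\begin{lemma}\label{surgery}
The gluing over $\partial U$ can be chosen so that inserting one Kerr instanton with $\omega=1/n$ gives $M_0$ surgered along a regular fiber. The framing differs from the product framing by $n$ full twists.
\end{lemma}

\begin{proof}
On Kerr, $\partial_\tau$ rotates $\RR^2$ with weight $n$ and $S^2$ with weight $-1$. The orbit space of its compact core is a ball, and the orbits that are not free lie in $\RR^2\times\{\text{poles}\}$. After the insertion, the orbit space over $U$ is therefore still a solid torus. However, the orbits that are not free now project to an \emph{arc}.

The preimage of this arc is a two-sphere rotated with weight $n$. The normal weights at its poles are $\pm1$. Their difference is $n$ times the normal Euler number, which must vanish since $n\ge3$. So the preimage of a ball $B$ around the arc is $S^2\times D^2$, with weights $(n,\pm1)$.

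Replacing this piece by $B\times S^1$ undoes a surgery on a fiber. Trivializing the action on the boundary $S^2\times S^1$ rotates $S^2$ a total of $n$ times, which gives the stated framing. The result is a circle bundle over $U$. It differs from that of $M_0$ by a relative Euler class in $H^2(U,\partial U)\cong\ZZ$. Changing the gluing by a map $\partial U\to S^1$ makes this class zero.
\end{proof}

\section{Ricci flow with collapsing fibers}

In this section we work under the assumptions of Theorem \ref{glue}, for $t\ge t_0\gg1$. Constants do not depend on $t_0$. We often omit the index $p$ and sums over $p\in S$.

\subsection{The approximate solution}

Let $w$ be normal coordinates on disjoint orbifold balls $B(p,3\varepsilon)$. Choose a connection $\theta$ on the bundle that is the standard one on these balls. Let $\chi_1(w)$ equal $1$ for $|w|\le\varepsilon$ and $0$ for $|w|\ge2\varepsilon$. At time $t$ attach $K_p$ by $y=2\sqrt t\,w$, and define
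\begin{equation}\label{approx}
\bar g=
\begin{cases}
g_K+\chi_0\,(4tg_O-dy^2)&\text{for }|w|\le\varepsilon,\text{ including the core of }K_p,\\
4tg_O+\theta^2+\chi_1\,(g_K-g_0)&\text{outside }\{r\le2R_0\}.
\end{cases}
\end{equation}
The two formulas agree on the overlap. The vector field $\partial_t|_y+\chi_0(2t)^{-1}y\cdot\partial_y$ equals $\partial_t|_w$ for $r\ge2R_0$. We use its flow to identify all time slices with $M$, and denote the corresponding derivative by $\partial_t$.

Let $d$ be a smooth positive function on $O\setminus S$ that equals $|w|$ on the balls. Put $\rho=2\sqrt t\,d$, extended by $r$ over the cores, so that $1\le\rho\le C\sqrt t$. After unrolling the fibers, $\bar g$ has bounded geometry at scale $\rho$.

Let $[f]_0(x,t)$ be the scale invariant spatial $C^{1/2}$ norm of the components of $f$ on a small ball of radius comparable to $\rho$ about $x$. Let $[h]_2$ be the corresponding $C^{2,1/2}$ norm plus $\rho^2[\partial_th]_0$. We use the same notation on $K\times\RR$.

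No regularity in time is required of the sources. We use the Schauder estimates for data that are H\"older in space and bounded in time \cite{Bra,Lie}. They bound $[h]_2$ by the supremum of $|h|+\rho^2[f]_0$ over a backward parabolic cylinder of size comparable to $\rho$, where $f$ is the source.

\begin{lemma}\label{error}
The error $E=\partial_t\bar g+2\Ric(\bar g)$ satisfies $[E]_0\le C/(t\rho)$.
\end{lemma}

\begin{proof}
For $r\le2R_0$ this follows by comparison with $g_K$. Elsewhere, choose local trivializations in which $\theta-d\tau=O(\rho^{-1})$. Where $\rho$ is comparable to $\sqrt t$, the metric $\bar g$ is within $O(\rho^{-1})$ of the Ricci flow $4tg_O+d\tau^2$, and so $E=O(\rho^{-3})$.

In the remaining region write $\bar g=e+b_1+b_2$, where
\[
e=dy^2+d\tau^2,\quad b_1=4tg_O-dy^2=O(\rho^2/t),\quad b_2=g_K-e=O(\rho^{-1}).
\]
Both $e$ and $e+b_2$ are Ricci-flat. Hence $\Ric(\bar g)-\Ric(e+b_1)=O(\rho^{-2}\cdot\rho^2t^{-1}\cdot\rho^{-1})$. Finally, $e+b_1$ is a Ricci flow and $\partial_tb_2=O(1/(t\rho))$.
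\end{proof}

Let $P=\partial_t-\Delta_{L,\bar g}$, and let $P_K=\partial_t-\Delta_{L,g_K}$ on $K\times\RR$.

For the outer model, write tensors in frames that are orthonormal for $4tg_O+\theta^2$. They become sections of the pullback of $\mathcal E=\operatorname{Sym}^2(TO\oplus\mathcal V)$, where $\mathcal V$ is the flat line bundle of vertical directions. The time derivative of the frame cancels the Ricci terms in $\Delta_L$. So the model operator is
\[
P_\infty=\partial_t|_w-(4t)^{-1}A-\partial_\tau^2,\qquad A=\Delta_O+2\mathring R_O,
\]
where $\Delta_O$ acts horizontally. By \eqref{approx},
\begin{equation}\label{compare}
\begin{aligned}
{}[(P-P_K)h]_0&\le Ct^{-1}[h]_2&&\text{for }|w|\le2\varepsilon,\\
[(P-P_\infty)h]_0&\le C\rho^{-3}[h]_2&&\text{for }\rho\ge R_0 .
\end{aligned}
\end{equation}

The operator $A$ has discrete spectrum on $O$. Fix
\[
\tfrac14<\gamma<\tfrac12\quad\text{with }-4\gamma\notin\operatorname{spec}A,\qquad\delta=\gamma+\tfrac14 .
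\]
Define Banach spaces $X$ and $Y$ of symmetric two-tensors on $M\times[t_0,\infty)$ by the norms
\[
\|h\|_X=\operatorname{ess\,sup}t^\gamma[h]_2,\qquad\|f\|_Y=\operatorname{ess\,sup}t^\delta\rho^{3/2}[f]_0 .
\]
Lemma \ref{error} gives $\|E\|_Y\le Ct_0^{\gamma-1/2}$.

\subsection{The linearized flow}

We begin on an instanton. No sign condition on $\Delta_L$ is needed.

\begin{lemma}\label{inner}
Let $K$ be nondegenerate and $0<\alpha\le5/6$. There is a linear map $f\mapsto(h,c)$ on $K\times\RR$, with $c:\RR\to\cT$ Lipschitz, such that
\[
P_Kh=f+o_{c(t)},\qquad[h]_2+|c|\le C\sup r^{2+\alpha}[f]_0 .
\]
If $f$ is independent of time, so are $h$ and $c$. If $c=0$, then $r^\alpha[h]_2$ obeys the same bound.
\end{lemma}

\begin{proof}
Let $X_\alpha$ and $Y_\alpha$ be the spaces with norms $\sup r^\alpha[\,\cdot\,]_2$ and $\sup r^{2+\alpha}[\,\cdot\,]_0$.

\emph{Step 1: the tail of $o_c$.} The tensor $o_c$ decays too slowly to lie in $Y_\alpha$, so we solve for its leading term explicitly. Let $\zeta$ be a smooth radial function on $\RR^3$ that equals $r^{-1}$ for $r\ge1$. For bounded $c$ put
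\[
k[c]=\chi_0\sum\nolimits_j\int_0^\infty A_j(c(t-s))\,\partial_je^{s\Delta_{\RR^3}}\zeta\,ds .
\]
Since $|\nabla e^{s\Delta_{\RR^3}}\zeta|\le Cr(r^2+s)^{-3/2}$, the integral is bounded by $C\sup|c|$. Schauder estimates give $[k[c]]_2\le C\sup|c|$. By \eqref{dipole},
\[
T[c]:=o_c-P_Kk[c]\quad\text{satisfies}\quad\|T[c]\|_{Y_\alpha}\le C\sup|c| .
\]

Choose a $\cT$-valued functional $\lambda$, given by integration against tensors supported in $\{r<R_0\}$, such that $\lambda(o_v)=v$. We will show that
\[
\tilde P:X_\alpha\to Y_\alpha,\qquad\tilde Pu=P_Ku+T[\lambda(u)],
\]
is an isomorphism. The lemma then follows with $u=\tilde P^{-1}f$, $c=-\lambda(u)$ and $h=u+k[c]$.

\emph{Step 2: injectivity.} Suppose $\tilde Pu=0$, and define $c,h$ as above. Then $P_Kh=o_c$ and $c=-\lambda(h)$. Both $\partial_th$ and $\Delta_Lh$ are bounded by $Cr^{-2}$, which lies in $L^2(K)$. So for fixed $s$, the difference $h(t+s)-h(t)$ is bounded in the domain of the self-adjoint operator $\Delta_L$ on $L^2$.

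Its projection to $\cK^\perp$ is a bounded solution of $\partial_tz=\Delta_Lz$ for all $t\in\RR$. By the spectral theorem it vanishes. Thus $h(t)=h(0)+o_{x(t)}$ for some $x(t)\in\cT$, and $o_{x'}=\Delta_Lh(0)+o_c$. By \eqref{pair}, $x'=c$ and $\Delta_Lh(0)=0$.

Since $c=-\lambda(h(0))-x$, we get $c'=-c$. As $c$ is bounded on $\RR$, it vanishes. Hence $u=h$ is a constant element of $\cK$ with $\lambda(u)=0$, so $u=0$.

\emph{Step 3: the estimate.} Since $|\Rm|\le Cr^{-3}$, \eqref{rough} and Schauder estimates give, for a fixed large $R$,
\[
\|u\|_{X_\alpha}\le C\|\tilde Pu\|_{Y_\alpha}+C\sup\nolimits_{r\le R}|u| .
\]
Suppose the last term cannot be dropped. Then there are $u_i$ of norm one with $\tilde Pu_i\to0$. After translation in time, a subsequence converges locally to a nonzero $u\in X_\alpha$. By dominated convergence, $k[\lambda(u_i)]\to k[\lambda(u)]$ locally. So $\tilde Pu=0$, which contradicts Step 2.

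\emph{Step 4: surjectivity.} On tensors of a fixed period in time, $\tilde P$ is a compact perturbation of the isomorphism $\partial_t-\Delta$. It is injective, hence invertible, and by Step 3 its inverse is bounded independently of the period. Given $f$, extend $f|_{[-i,i]}$ periodically, solve, and let $i\to\infty$.
\end{proof}

Let $a$ be a constant $\Gamma$-invariant symmetric tensor. Apply the lemma to $f=\Delta_L(\chi_0a)=O(r^{-3})$. By \eqref{pair} the resulting $c$ vanishes. We obtain a \emph{corrector} $\psi_a$, linear in $a$, with
\begin{equation}\label{corrector}
\Delta_L(\chi_0a+\psi_a)=0,\qquad\psi_a=O(|a|\,r^{-5/6}).
\end{equation}

We next solve the outer problem.

\begin{lemma}\label{outer}
There is a linear map $f\mapsto u$ with the following properties. If $\|f\|_Y\le1$, then $P_\infty u=\chi_0f$ and $[u]_2\le Ct^{-\gamma}$ on $\{\rho\ge R_0\}$. Moreover, for each $p$ and each time $t$ there is a constant $\Gamma$-invariant tensor $a_0$, with $|a_0|\le Ct^{-\gamma}$, such that at that time
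\begin{equation}\label{holder}
[u-a_0]_2\le Ct^{-\delta}\rho^{1/2}\qquad\text{for }\rho\ge R_0,\ |w|\le2\varepsilon .
\end{equation}
\end{lemma}

\begin{proof}
Extend $f$ by zero to $t<t_0$. Split $\chi_0f=f^0+f^\perp$ into its fiber average and the remainder.

\emph{The averaged part.} Put $s=\frac14\log t$ and $u^0=t^{-\gamma}v$. The equation $P_\infty u^0=f^0$ becomes
\[
(\partial_s-A-4\gamma)v=F\quad\text{on }O\times\RR,\qquad F=4t^{1+\gamma}f^0,\quad|F|\le Cd^{-3/2}.
\]
Let $G=(\partial_s-\Delta_O+1)^{-1}$ and $B=2\mathring R_O+4\gamma+1$. After integration in time, the kernels of $G$ and $\nabla G$ are bounded by $C\operatorname{dist}^{-1}$ and $C\operatorname{dist}^{-2}$. Hence
\begin{equation}\label{G}
|GF|\le C,\qquad|\nabla GF|\le Cd^{-1/2}.
\end{equation}

Since $-4\gamma\notin\operatorname{spec}A$, the equation $(\partial_s-A-4\gamma)v_1=BGF$ has a unique solution that is bounded in $L^2(O)$. It is obtained by integrating the decaying eigenmodes from the past and the growing ones from the future.

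Then $v=GF+v_1$ solves our equation, and $v=G(F+Bv)$. For small times $s$, the heat semigroup maps $L^2$ to $L^\infty$ with norm at most $Cs^{-3/4}$, which is integrable. So $v$ is bounded. Applying \eqref{G} to $F+Bv$ gives $|\nabla v|\le Cd^{-1/2}$.

Testing the equation against a bump function at scale $d$ shows that local averages of $v$ change at rate at most $Cd^{-3/2}$. So on a parabolic cylinder of size comparable to $d$ about a point $(x,s)$ near $p$, the section $v$ is within $Cd^{1/2}$ of the $\Gamma$-invariant constant $v(p,s)$. Schauder estimates now give the claims for $u^0$, with $a_0=t^{-\gamma}v(p,s)$, because $t^{-\gamma}d^{1/2}$ is comparable to $t^{-\delta}\rho^{1/2}$.

\emph{The remainder.} Solve $P_\infty u^\perp=f^\perp$ on $\{\rho\ge R_0/2\}$ with zero initial and boundary values. The solution has zero fiber averages. By the inequalities of Kato and Poincar\'e, its fiberwise $L^2$ norm $U$ satisfies, in the weak sense,
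\[
\big(\partial_t-(4t)^{-1}\Delta_O\big)U\le-\tfrac12U+Ct^{-\delta}\rho^{-3/2}.
\]
For large fixed $\Lambda$ and $C'$, the function $C't^{-\delta}(\Lambda+\rho^2)^{-3/4}$ is a supersolution, so it bounds $U$. Interior estimates give $[u^\perp]_2\le Ct^{-\delta}\rho^{1/2}$ for $\rho\ge R_0$. Take $u=u^0+u^\perp$.
\end{proof}

Let $\eta$ be a cutoff equal to $1$ for $\rho\le t^{1/4}$ and to $0$ for $\rho\ge2t^{1/4}$. From now on $c=(c_p)$ takes values in $\bigoplus_p\cT_p$.

\begin{proposition}\label{linear}
For large $t_0$ there is a linear map $f\mapsto(h,c)$ on $Y$, with $c$ continuous, such that
\[
Ph-\eta\,o_c=f,\qquad\|h\|_X+\sup t^\delta|c|\le C\|f\|_Y .
\]
\end{proposition}

\begin{proof}
Let $\|f\|_Y\le1$, and take $u$ from Lemma \ref{outer}. Near $p$, let $\pi u$ be the projection of the components of $u$ to the $\Gamma$-invariant tensors, and let $\bar a(t)$ be its average over $\{r=2R_0\}$. Set
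\[
a=\chi_0\pi u+(1-\chi_0)\bar a,\qquad h_1=\chi_0u+\chi_1\psi_a,
\]
where $\psi_a$ means $\psi_{a(x,t)}(x)$. Then $\|h_1\|_X\le C$, and $a-a_0$ also satisfies \eqref{holder}, including on the core. We claim that $f_1=f-Ph_1$ satisfies
\begin{equation}\label{f1}
[f_1]_0\le Ct^{-\delta}\rho^{-17/8}.
\end{equation}

We have $f_1=(1-\chi_0^2)f-\mathcal R(u,a)$, where
\[
\mathcal R(u,a)=P(\chi_0u+\chi_1\psi_a)-\chi_0P_\infty u .
\]
The term $(1-\chi_0^2)f$ is supported where $\rho$ is bounded, so it satisfies \eqref{f1}. The operator $\mathcal R$ is linear in $(u,a)$, and by \eqref{compare} and \eqref{corrector},
\begin{equation}\label{R}
[\mathcal R(u,a)]_0\le C\rho^{-17/6}\big([u]_2+[a]_2\big).
\end{equation}
This proves \eqref{f1} wherever $\chi_1\ne1$, since there $\rho$ is comparable to $\sqrt t$.

Where $\chi_1=1$, fix the time and write $(u,a)=(u-a_0,a-a_0)+(a_0,a_0)$. By \eqref{holder} and \eqref{R}, the first part contributes at most $Ct^{-\delta}\rho^{-7/3}$. For the second part, $P_K(\chi_0a_0+\psi_{a_0})=0$ and $P_\infty a_0=O(|a_0|/t)$. So \eqref{compare} and \eqref{R} give
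\[
[\mathcal R(a_0,a_0)]_0\le Ct^{-\gamma}\min\{t^{-1},\rho^{-17/6}\}\le Ct^{-\gamma}\,t^{-1/4}\rho^{-17/8}.
\]
This proves \eqref{f1}.

Apply Lemma \ref{inner} with $\alpha=1/8$ to $t^\delta\eta f_1$, extended by zero. If $(\tilde h,\tilde c)$ is the result, put $h_2=t^{-\delta}\eta\tilde h$ and $c=t^{-\delta}\tilde c$.

The remaining error $P(h_1+h_2)-\eta o_c-f$ has two parts. The term $(\eta^2-1)f_1$ and the commutator with $\eta$ are supported in $\{\rho\ge t^{1/4}\}$ and are $O(t^{-\delta}\rho^{-2})$. The terms coming from $P-P_K$ and from differentiating $t^{-\delta}$ are supported in $\{\rho\le2t^{1/4}\}$ and are $O(t^{-1-\delta})$. So the error has $Y$-norm at most $Ct_0^{-1/8}$, and a Neumann series removes it.
\end{proof}

\subsection{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{glue}]
We realize the term $\eta o_c$ by moving the instantons with velocity $c$.

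\emph{Step 1: moving the instantons.} For small $q\in\bigoplus_p\cT_p$ choose diffeomorphisms $\Phi_q$ of $O$, depending smoothly on $q$, with $\Phi_0=\mathrm{id}$. We require that on $B(p,2\varepsilon)$ the map $\Phi_q$ is the hyperbolic translation by $q_p$. This translation commutes with the local group, because $q_p$ is invariant.

Given $c$ with $|c|\le Ct^{-\delta}$, put
\[
q(t)=-\int_t^\infty\frac{c(s)}{2\sqrt s}\,ds,\qquad|q(t)|\le Ct^{1/4-\gamma}.
\]
The integral converges because $\delta>1/2$. Let $V=(\Phi_q^{-1})_*\partial_t\Phi_q$, lifted horizontally, so that $\partial_t\Phi_q^*g_O=\Lie_V\Phi_q^*g_O$. On $B(p,2\varepsilon)$ the field $V$ is Killing for $g_O$. In the coordinates $y$ it is linear in $c$, smooth in $(q,w)$, and equal to $c$ at $q=w=0$. Define
\begin{gather*}
\bar g_q=\bar g+4t(\Phi_q^*g_O-g_O),\qquad Z=\chi_0V+\chi_1\xi_c,\\
E_q=\partial_t\bar g_q+2\Ric(\bar g_q)-\Lie_Z\bar g_q,\qquad D=E_q-E+\eta\,o_c .
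\end{gather*}
Note that $\bar g_q=\bar g$ for $|w|\le2\varepsilon$.

For $\rho\le t^{1/4}$ we have $D=-\Lie_{\chi_0(V-c)}\bar g-\Lie_{Z_c}(\bar g-g_K)$, and so
\[
[D]_0\le C|c|\,\big(|q|\rho^{-2}+t^{-1/2}\big).
\]
For $\rho\ge t^{1/4}$, the term $4t\,\partial_t\Phi_q^*g_O$ cancels $4t\,\Lie_V\Phi_q^*g_O$. Of the remaining terms, $\Lie_V(\theta^2+\chi_1(g_K-g_0))$ and $\eta o_c$ are $O(|c|\rho^{-2})$, and $\Lie_{\chi_1\xi_c}\bar g$ is $O(|c|\rho^{-11/6})$. Finally, changing the base metric changes the error $E$ by $O(|q|t^{-3/2})$. Thus
\[
[D]_0\le C\big(|c|\rho^{-11/6}+|q|t^{-3/2}\big).
\]

It follows that $\|D\|_Y\le Ct_0^{-\kappa}\sup t^\delta|c|$ for some $\kappa>0$. All these terms are smooth in $q$ and affine in $c$. So the same computation shows that $c\mapsto D$ has Lipschitz constant at most $Ct_0^{-\kappa}$ on bounded sets.

\emph{Step 2: the fixed point.} We look for $g=\bar g_q+h$ satisfying
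\begin{equation}\label{deturck}
\partial_tg=-2\Ric(g)+\Lie_{\mathcal W+Z}\,g,\qquad\mathcal W^k=g^{ij}\big(\Gamma(g)^k_{ij}-\Gamma(\bar g_q)^k_{ij}\big).
\end{equation}
Let $P_q=\partial_t-\Delta_{L,\bar g_q}$, and let $\mathcal Q_q(h)$ be the nonlinear part of the Ricci--DeTurck operator at $\bar g_q$. Then \eqref{deturck} is equivalent to
\begin{equation}\label{fixed}
Ph-\eta\,o_c=(P-P_q)h+\mathcal Q_q(h)+\Lie_Zh-D-E .
\end{equation}

For $f$ in the unit ball of $Y$, take $(h,c)$ from Proposition \ref{linear}, and let $\mathcal F(f)$ be the right side of \eqref{fixed}. We have
\[
[(P-P_q)h]_0\le C|q|t^{-1}[h]_2,\quad[\mathcal Q_q(h)]_0\le C\rho^{-2}[h]_2^2,\quad[\Lie_Zh]_0\le C|c|\rho^{-1}[h]_2 .
\]
Since $1\le\rho\le C\sqrt t$, each of these terms has $Y$-norm at most $Ct_0^{1/4-\gamma}$. Their Lipschitz constants in $f$ obey the same bound. Together with Step 1 and $\|E\|_Y\le Ct_0^{\gamma-1/2}$, this shows that $\mathcal F$ is a contraction of the unit ball when $t_0$ is large.

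Its fixed point gives a solution of \eqref{deturck} on $[t_0,\infty)$. The coefficients are smooth in space, so by Schauder estimates $g$ is smooth in space for $t>t_0$. Pulling back by the flow of $-(\mathcal W+Z)$ gives a Ricci flow on $M\times[2t_0,\infty)$, which is then smooth in time as well.

\emph{Step 3: the asymptotics.} From $[h]_2\le Ct^{-\gamma}$ we get $|\Rm(g)|\le C\rho^{-2}$ and $|\Ric(g)|\le C(t^{-1}+t^{-\gamma}\rho^{-2})$. Therefore
\[
\int_M|\Ric|^2dV\le C\big(t^{-1/2}+t^{-2\gamma}\big)\longrightarrow0 .
\]
The fibers and the cores have bounded diameter, and $h,q\to0$. Hence $(M,t^{-1}g(t))\to(O,4g_O)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Orient $M$ so that $\sigma\le0$, and put $e=2\chi+3\sigma$. Start with $M_0$ as in \eqref{M0}, or with $S^3\times S^1$ if $m=0$. Take $O_n$ from Lemma \ref{knot} and the bundle from Lemma \ref{surgery}. At distinct points of $L$, insert $k$ Kerr instantons and $j$ negatively oriented Chen--Teo instantons, where $j+k\ge1$. The first one has $\omega=1/n$.

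By Proposition \ref{nondeg} and Theorem \ref{glue}, the resulting manifold $M'$ carries a flow with the required properties. It remains to choose the data so that $M'\cong M$.

By Lemma \ref{surgery}, a first Kerr instanton turns $M_0$ into $S^4$ if $m=0$. If $m\ge1$, it adds an $S^2$-bundle over $S^2$ as a summand, with framing determined by the parity of $n$. Each further Kerr instanton is a surgery on a circle in a simply connected manifold. It adds another such summand, and both framings are available through $\omega=1/n$ and $\omega=1/n-1$. Using Chen--Teo in place of Kerr adds one more summand $\CPb$, which makes the framing irrelevant.

Suppose $M=mK3\#\ell(S^2\times S^2)$. Then $e=4(\ell-m+1)$. Use Block A with $j=0$ and $k=\ell-m+1\ge1$. Choose the parity of $n$ and the values of $\omega$ so that all the surgeries are spin. Then $M'\cong M$.

Suppose now that $M$ is not spin, and write $-\sigma=4m+j$ with $0\le j\le3$. Since $\chi\equiv\sigma\pmod2$, we have $e\equiv\sigma\equiv3j\pmod4$. So $e=3j+4k$ for an integer $k$. The only positive values of $e$ for which $k<0$ are $e=2$, with $j=2$, and $e=1,5$, with $j=3$. These are excluded, so $k\ge0$ and $j+k\ge1$.

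Use Block B with these $m,j,k$. Then $M'$ is the connected sum of $4m+j$ copies of $\CPb$ and $m+j+k-1$ sphere bundles over $S^2$. Hence
\[
\sigma(M')=-4m-j,\qquad\chi(M')=6m+3j+2k,\qquad2\chi(M')+3\sigma(M')=e .
\]
If $m+j>0$, then $M'$ is not spin. If $m=j=0$, then $k\ge2$, and we choose the last framing so that $M'$ is not spin. In either case $M'$ is a connected sum of copies of $\CP$ and $\CPb$ with the same $\chi$ and $\sigma$ as $M$. Therefore $M'\cong M$.
\end{proof}

\end{document}
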